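\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\Hh}{\mathcal H}
\newcommand{\U}{\mathcal U}
\newcommand{\T}{\mathcal T}
\newcommand{\Ric}{\operatorname{Ric}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Optimal dimension estimates]{The optimal constant in the dimension estimate for polynomial growth harmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on an $RCD^*(0,N)$ space with asymptotic volume ratio $\theta$, the harmonic functions of growth at most $q$ span a space of dimension at most
$\big((\frac N{N-1})^{N-1}\frac{2\theta}{(N-1)!}+o(1)\big)q^{N-1}$, with an error that is uniform in the space. For every integer $N\ge3$ and every $\theta\in(0,1)$, this constant is attained by a single smooth manifold. We also construct manifolds with nonnegative Ricci curvature and Euclidean volume growth on which all polynomial growth harmonic functions are constant, and we lower the exponent $N-1$ when $\theta=0$.
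\end{abstract}
\maketitle

\section{Introduction}

The $RCD^*(0,N)$ condition of \cite{AGS,EKS} extends to metric measure spaces the notion of nonnegative Ricci curvature in dimension at most $N$. The Laplacian of such a space is linear, so one can count its harmonic functions. The goal of this paper is to determine how large this count can be.

Throughout, $(X,d,m)$ is a noncompact $RCD^*(0,N)$ space with full support, $1<N<\infty$ and $p\in X$. We set
\begin{gather*}
H^q(X)=\{u\text{ harmonic on }X:\ |u(x)|\le C_u(1+d(x,p))^q\},\\
\theta(X)=\lim_{R\to\infty}\frac{\Hh^N(B_R(p))}{\omega_NR^N}\in[0,1],\qquad
W_N=\frac{2}{\Gamma(N)},\qquad A_N=\Big(\frac N{N-1}\Big)^{N-1}.
\end{gather*}
Here $\Hh^N$ is the Hausdorff measure, so $\theta(X)=0$ unless $N$ is an integer. Recall that $\dim H^q(\R^n)\sim W_nq^{n-1}$.

For manifolds with $\Ric\ge0$, Colding--Minicozzi \cite{CM97} proved Yau's conjecture that $H^q$ is finite dimensional. The bound
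\begin{equation}\label{e:old}
\dim H^q(X)\le C(N)q^{N-1}
\end{equation}
is due to Colding--Minicozzi \cite{CM98} and Li \cite{Li} for manifolds, and to Hua--Kell--Xia \cite{HKX} for $RCD^*(0,N)$ spaces. For manifolds, \cite{CM98} gives more precisely $C(N)\theta q^{N-1}+o(q^{N-1})$. Following Li--Wang \cite{LW}, Huang \cite{Hu20,Hu21} showed that $q^{1-N}\dim H^q\to W_N\theta$ if $\theta>0$ and the tangent cone at infinity is unique.

Yau also asked whether $\dim H^q(M^n)\le\dim H^q(\R^n)$. This holds under additional hypotheses \cite{LT,CL,LWX} and can fail for non-integer $q$ \cite{Do}. Two recent preprints of OpenAI show that it can fail for integer $q$. The first \cite{O1} treats some even dimension $n\ge8$. The second \cite{O2} gives, for $\frac49<\theta<1$, $c<\frac94\theta$ and each large integer $q$, a metric on $\R^3$ with $\Ric\ge0$, volume ratio $\theta$ and $\dim H^q\ge c(q+1)^2$. That metric depends on $q$, and the optimality of $\frac94$ is not addressed there.

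\medskip

The first part of the paper concerns upper bounds. Nothing is assumed about tangent cones or collapsing.

\begin{thm}[Dimension estimate]\label{t:upper}
There is a function $\varepsilon_N(q)$, depending only on $N$ and tending to $0$ as $q\to\infty$, such that every $RCD^*(0,N)$ space satisfies
\[
\dim H^q(X)\le\big(A_NW_N\,\theta(X)+\varepsilon_N(q)\big)q^{N-1},\qquad q\ge1 .
\]
Moreover, $\liminf_{q\to\infty}q^{1-N}\dim H^q(X)\le W_N\,\theta(X)$.
\end{thm}

When $\theta=0$ the exponent drops.

\begin{thm}[Gap in the exponent]\label{t:gap}
Let $D$ be the largest integer less than $N$. If $\theta(X)=0$, then $\dim H^q(X)\le C(N,\epsilon)q^{D-1+\epsilon}$ for all $\epsilon>0$ and $q\ge1$.
\end{thm}

The example $\R^D$ shows that $D-1$ cannot be lowered. In particular, the exponent in \eqref{e:old} is not optimal for any non-integer $N$.

\medskip

The second part shows that the constant in Theorem \ref{t:upper} is the best possible. Let $\mathcal G(n,\theta)$ be the set of complete smooth metrics on $\R^n$ with $\Ric\ge0$ and asymptotic volume ratio $\theta$.

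\begin{thm}[Optimality]\label{t:sharp}
Let $n\ge3$ and $0<\theta<1$.
\begin{enumerate}[(a)]
\item There is $g\in\mathcal G(n,\theta)$ with $\limsup_{q\to\infty}q^{1-n}\dim H^q(\R^n,g)=A_nW_n\theta$.
\item $\lim_{q\to\infty}\,q^{1-n}\max_{g\in\mathcal G(n,\theta)}\dim H^q(\R^n,g)=A_nW_n\theta$.
\end{enumerate}
\end{thm}

Letting $\theta\to1$ and using Theorem \ref{t:upper}, we obtain the asymptotic answer to Yau's comparison question.

\begin{coro}
For every integer $n\ge3$,
\[
\lim_{q\to\infty}\ \max_X\ \frac{\dim H^q(X)}{\dim H^q(\R^n)}=\Big(\frac n{n-1}\Big)^{n-1},
\]
whether $X$ ranges over $RCD^*(0,n)$ spaces or over complete $n$-manifolds with $\Ric\ge0$. In each of these dimensions, one fixed manifold violates Yau's inequality for infinitely many integers $q$.
\end{coro}

By the last assertion of Theorem \ref{t:upper}, the $\limsup$ in Theorem \ref{t:sharp}(a) cannot be a limit. Our construction also shows that there is no lower bound in terms of $\theta$.

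\begin{thm}[Liouville theorem for all growth rates]\label{t:none}
For $n\ge3$ and $0<\theta<1$ there is $g\in\mathcal G(n,\theta)$ for which $\bigcup_qH^q(\R^n,g)$ is finite dimensional. If $\theta$ is at most a constant $\theta_0(n)>0$, then $g$ can be chosen so that every harmonic function of polynomial growth is constant.
\end{thm}

Thus the hypotheses on tangent cones in the existence theorems of Ding \cite{Di}, Xu \cite{Xu} and Huang \cite{Hu21} cannot be dropped. We do not know whether the $\epsilon$ in Theorem \ref{t:gap} can be removed, and we make no optimality claim for the constant when $N=2$.

The factor $A_N$ has a simple origin. Only the \emph{mean} of the growth orders of $k$ harmonic functions is bounded below by the spectrum at infinity. By Weyl's law, the mean of the first $k$ frequencies is about $\frac{N-1}N$ times the largest one. Our upper bounds develop the trace and determinant arguments of \cite{Li,CM98,LW,Hu20}.

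The examples are slowly varying cones, as in Colding--Naber \cite{CN}, and their plan is that of \cite{O2}. From that paper come the ideas of permuting a band of eigenlines cyclically through isolated double eigenvalues, and of tuning a small control at each crossing so that forward and backward solutions match. Three ingredients are new.
\begin{itemize}
\item We produce crossings in every dimension from a reflection and the two-term Weyl law. For small $\theta$ we reach every level of the spectrum.
\item We isolate the crossings without using conformal invariance.
\item We control the adjoint equation, whose solutions depend only on smaller radii. The controls can then be chosen one annulus at a time, and infinitely many bands fit on one manifold.
\end{itemize}
No result of \cite{O1,O2} is used in the proofs.

Section \ref{s:pre} recalls the necessary background. Theorems \ref{t:upper} and \ref{t:gap} are proved in Section \ref{s:upper}. In Section \ref{s:cross} we construct loops of metrics on the sphere, and in Section \ref{s:cone} we study the associated cones. The last section contains the proofs of Theorems \ref{t:sharp} and \ref{t:none}.

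\section{Preliminaries}\label{s:pre}

We write $B_r=B_r(p)$ and $\nu=N-1$. For $\lambda\ge0$ and $b>0$, let $\alpha(\lambda,b)$ be the largest root of
\[
\alpha(\alpha+(\nu-1)b)=\lambda,
\]
and put $\alpha(\lambda)=\alpha(\lambda,1)$. For a compact space $Y$ with eigenvalues $0=\lambda_0<\lambda_1\le\cdots$, put $\alpha_i(Y)=\alpha(\lambda_i)$.

We use the Bishop--Gromov inequality and the compactness of normalized pointed $RCD^*(0,N)$ spaces under pointed measured Gromov--Hausdorff (pmGH) convergence. We also use the following known facts.

\begin{thm}\label{t:facts}
\begin{enumerate}[(a)]
\item \cite{HKX,AH} If $u$ is harmonic on $B_r(x)$, then
\[
u(x)^2\le \frac{C(N)}{m(B_r(x))}\int_{B_r(x)}u^2dm .
\]
Along a pmGH convergent sequence, locally uniformly bounded harmonic functions subconverge locally uniformly to a harmonic function.
\item \cite{DG18,BGHZ} Either $N$ is an integer and $m$ is a multiple of $\Hh^N$, or $X$ has Hausdorff dimension at most $D$, the largest integer less than $N$. The quantity $\Hh^N(B_r(x))$ is continuous under pmGH convergence of $RCD^*(0,N)$ spaces.
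\item \cite{DG16,Ke,DG18,Hu20} If $\theta(X)>0$, every tangent cone at infinity is the metric measure cone over an $RCD^*(0,\nu)$ space $(Y,\Hh^\nu)$ of diameter at most $\pi$ and volume $\theta(X)|S^\nu|$. A harmonic function on a ball about the vertex has a locally uniformly convergent expansion $\sum c_ir^{\alpha_i(Y)}\varphi_i$, where the $\varphi_i$ are orthonormal eigenfunctions of $Y$.
\end{enumerate}
\end{thm}

For integer $\nu$ and $\delta>0$, let $\mathcal Y_\delta$ be the class of $RCD^*(0,\nu)$ spaces $(Y,\Hh^\nu)$ with diameter at most $\pi$ and $\theta_Y:=\Hh^\nu(Y)/|S^\nu|\ge\delta$. This class is compact, and $\theta_Y$ is continuous on it \cite{DG18}.

\begin{lem}[Uniform Weyl law]\label{l:weyl}
As $i\to\infty$, uniformly for $Y\in\mathcal Y_\delta$,
\[
\alpha_i(Y)=(1+o(1))\big(i/(W_N\theta_Y)\big)^{1/\nu}.
\]
\end{lem}

\begin{proof}
Let $Z_Y(t)=(4\pi t)^{\nu/2}\sum_ie^{-t\lambda_i}$. This is nondecreasing in $t$ by the Li--Yau inequality \cite{GM}. It is continuous in $Y$ and tends to $\Hh^\nu(Y)$ as $t\to0$, by \cite{AHT}. By Dini's theorem the convergence is uniform on $\mathcal Y_\delta$.

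Suppose $Y_j\to Y$ and $\Lambda_j\to\infty$. The Laplace transforms of the measures $\Lambda_j^{-\nu/2}\sum_i\delta_{\lambda_i(Y_j)/\Lambda_j}$ then converge to $\Hh^\nu(Y)(4\pi t)^{-\nu/2}$. By the continuity theorem for Laplace transforms, their masses on $[0,1]$ tend to
\[
\frac{\Hh^\nu(Y)}{(4\pi)^{\nu/2}\Gamma(\nu/2+1)}=W_N\theta_Y .
\]
Since $\mathcal Y_\delta$ is compact and $\alpha(\lambda)\sim\sqrt\lambda$, the lemma follows.
\end{proof}

\begin{thm}[Ivrii \cite{Iv}]\label{t:ivrii}
Let $\Omega$ be a compact Riemannian $\nu$-manifold with smooth boundary whose periodic billiard trajectories have measure zero. Then the number of Neumann $(+)$ or Dirichlet $(-)$ eigenvalues not exceeding $\lambda$ is
\[
c_\nu|\Omega|\lambda^{\nu/2}\pm c_\nu'|\partial\Omega|\lambda^{(\nu-1)/2}+o(\lambda^{(\nu-1)/2}),\qquad c_\nu,c'_\nu>0 .
\]
\end{thm}

\section{Upper bounds for the dimension}\label{s:upper}

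Let $V$ be the span of $k$ linearly independent functions $u_i\in H^{q_i}(X)$, $0\le i<k$. The form $Q_r(u)=\int_{B_r}u^2dm$ is positive definite on $V$ for large $r$, since its kernels decrease and have trivial intersection. The function $\phi(r)=\log\det Q_r$ is nondecreasing. The Hadamard and Bishop--Gromov inequalities give
\begin{equation}\label{e:det}
\phi(r)\le\sum_i(2q_i+N)\log r+C_V\qquad(r\ge1).
\end{equation}
Let $n_R(\rho)$ be the least number of balls of radius $\rho R$ that cover $B_{2R}$, and let $\bar n(\rho)=\limsup_{R\to\infty}n_R(\rho)$. For $\rho\le3$ we have $n_R(\rho)\le C(N)\rho^{-N}$.

\begin{lem}\label{l:cover}
For $q\ge1$ we have $\dim H^q(X)\le C(N)\int_{1/q}^3\bar n(\rho)\,d\rho$.
\end{lem}

\begin{proof}
Take all $q_i=q$. By \eqref{e:det} there are arbitrarily large $R$ with $\phi(3R)-\phi(R)\le Ckq$. For $w=R/q$,
\[
\frac1R\int_R^{2R}(\phi(r+w)-\phi(r))\,dr\le\frac{\phi(3R)-\phi(R)}q\le Ck .
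\]
Let $\tau(r)$ be the trace of $Q_r$ with respect to $Q_{r+w}$. The arithmetic-geometric mean inequality gives $\tau(r)\ge k\exp(-(\phi(r+w)-\phi(r))/k)$. By Jensen's inequality, $R^{-1}\int_R^{2R}\tau\,dr\ge ke^{-C}$.

If $v_1,\dots,v_k$ is $Q_{r+w}$-orthonormal and $x\in B_r$, then Theorem \ref{t:facts}(a) gives
\[
\sum_iv_i(x)^2=\max\{u(x)^2:u\in V,\ Q_{r+w}(u)=1\}\le\frac{C}{m(B_{r+w-d(p,x)}(x))}.
\]
Integrate over $x\in B_r$ and $r\in[R,2R]$, and substitute $\rho R=r+w-d(p,x)$. We obtain
\[
k\le C\int_{1/q}^3\int_{B_{2R}}\frac{dm(x)}{m(B_{\rho R}(x))}\,d\rho .
\]
By doubling, each ball of radius $\rho R$ contributes at most $2^N$ to the inner integral. That integral is therefore at most $2^Nn_R(\rho)$. Let $R\to\infty$ and apply Fatou's lemma.
\end{proof}

\begin{lem}\label{l:nbar}
\begin{enumerate}[(a)]
\item For $\delta>0$ there is $\rho_\delta=\rho_\delta(N)>0$ such that $\theta(X)\le\delta$ implies $\bar n(\rho)\le C(N)\delta\rho^{-N}$ for $\rho\le\rho_\delta$.
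\item If $\theta(X)=0$ and $s>D$, then $\bar n(\rho)\le C(N,s)\rho^{-s}$ for $\rho\le3$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\delta\ge0$, let $\mathcal C_\delta$ be the class of normalized pointed $RCD^*(0,N)$ spaces $(Z,z)$ with $\Hh^N(B_r(z))\le\delta\omega_Nr^N$ for all $r$. By Theorem \ref{t:facts}(b), this class is compact and contains all tangent cones at infinity of $X$ when $\theta(X)\le\delta$. Note that if finitely many open balls cover $\bar B_r(z)$, then balls with the same radii cover the corresponding closed ball in every sufficiently close pointed space.

(a) For $(Z,z)\in\mathcal C_\delta$, cover $\bar B_2(z)$ by finitely many open balls with radii $r_i\le1$ and $\sum r_i^N\le C\delta$. By compactness, finitely many lists of radii serve a whole neighbourhood of $\mathcal C_\delta$. Let $\rho_\delta$ be the least radius that occurs. For large $R$ the space $(X,d/R,p)$ lies in this neighbourhood. For $\rho\le\rho_\delta$, a ball of radius $r_i$ is covered by $C(r_i/\rho)^N$ balls of radius $\rho$. Summing over $i$ gives (a).

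(b) The spaces in $\mathcal C_0$ have Hausdorff dimension less than $s$. Hence each closed unit ball is covered by finitely many open balls with $r_i\le\frac12$ and $\sum r_i^s\le1$. By compactness we may require $r_i\ge r_*(N,s)>0$.

The class $\mathcal C_0$ is invariant under rescaling and change of base point. Starting from $\bar B_3(z)$, we may therefore apply this covering repeatedly to every ball of radius greater than $\rho/2$. The final radii lie in $[r_*\rho/2,\rho/2]$, and their $s$-th powers sum to at most $3^s$. So there are at most $(6/(r_*\rho))^s$ final balls. This holds in every tangent cone at infinity, which gives (b).
\end{proof}

\begin{lem}\label{l:sum}
If $\theta(X)>0$, then $\sum_{i<k}q_i\ge\inf_Y\sum_{i<k}\alpha_i(Y)$, where $Y$ ranges over the cross sections of the tangent cones at infinity.
\end{lem}

\begin{proof}
Let $R_j\to\infty$. Rescale distances by $R_j^{-1}$, normalize the measure, and choose a basis of $V$ that is orthonormal in $L^2(B_2)$. Along a subsequence, the spaces converge to a cone $C(Y)$ and the bases converge locally uniformly on $B_2$ to harmonic functions.

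The Gram matrix of the limits on $B_2$ is at most the identity. Their Gram matrix on $B_1$ has determinant $\lim e^{\phi(R_j)-\phi(2R_j)}$. The functions $r^{\alpha_i}\varphi_i$ are orthogonal on both balls, and the ratio of their squared norms is $2^{-2\alpha_i-N}$. By the min-max principle, the determinant is at most $\prod_{i<k}2^{-2\alpha_i(Y)-N}$. Thus
\[
\liminf_{R\to\infty}\big(\phi(2R)-\phi(R)\big)\ge\log2\cdot\inf_Y\sum_{i<k}(2\alpha_i(Y)+N).
\]
Sum over dyadic $R$ and compare with \eqref{e:det}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:upper} and \ref{t:gap}]
Theorem \ref{t:gap} follows from Lemmas \ref{l:cover} and \ref{l:nbar}(b) with $s=D+\epsilon$.

Fix $\delta>0$ and write $\theta=\theta(X)$. If $\theta\le\delta$, Lemmas \ref{l:cover} and \ref{l:nbar}(a) give
\[
\dim H^q(X)\le C(N)\big(\delta q^{N-1}+\rho_\delta^{1-N}\big).
\]
If $\theta>\delta$, Lemmas \ref{l:sum} and \ref{l:weyl} give
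\begin{equation}\label{e:mean}
\frac1k\sum_{i<k}q_i\ge(1-o(1))\frac{\nu}{\nu+1}\Big(\frac k{W_N\theta}\Big)^{1/\nu}\qquad(k\to\infty),
\end{equation}
where the error depends only on $N$, $\delta$ and $k$. Taking $q_i=q$ shows that
\[
\dim H^q(X)\le\max\{k_0(N,\delta),\ (1+\delta)A_NW_N\theta q^\nu\}.
\]
Since $\delta$ is arbitrary, the first assertion follows.

For the second assertion we may assume $\theta>0$. Suppose that $\dim H^q(X)\ge\beta q^\nu$ for all large $q$. Then there are linearly independent $u_i\in H^{q_i}(X)$ with $q_i=((i+1)/\beta)^{1/\nu}$ for large $i$. Now \eqref{e:mean} forces $\beta\le W_N\theta$.
\end{proof}

\section{Crossings of eigenvalues}\label{s:cross}

From now on $N=n\ge3$, $\nu=n-1$ and $0<\theta<1$. Let $h_\circ=\theta^{2/\nu}g_{S^\nu}$, let $\sigma$ be its volume form, and let $\mathcal M$ be the space of smooth metrics on $S^\nu$ with volume form $\sigma$. We work in the subspace of mean-zero functions in $L^2(\sigma)$, with norm $\|\cdot\|$. On it $L_h=-\Delta_h$ has eigenvalues $\lambda_1\le\lambda_2\le\cdots$. We write $E_k(h)$ for the span of the first $k$ eigenfunctions.

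The superscript $\circ$ denotes the trace-free part of a symmetric tensor, and $\odot$ denotes the symmetric product. For trace-free $\zeta$, the metrics $he^{s\zeta}$ lie in $\mathcal M$, and
\begin{equation}\label{e:var}
\frac d{ds}\Big|_{s=0}\langle L_{he^{s\zeta}}u,v\rangle=-\int\langle\zeta,(du\odot dv)^\circ\rangle\,d\sigma .
\end{equation}

Call a metric \emph{symmetric} if it is invariant under the reflection $x_0\mapsto-x_0$. In that case let $\lambda_j^+$ and $\lambda_j^-$, $j\ge1$, be its even and odd eigenvalues. Call $i\ge1$ \emph{closable} in $\U\subset\mathcal M$ if, for some $j,l$ with $j+l=i+1$, the difference $\lambda_j^+-\lambda_l^-$ takes both strict signs along a path of symmetric metrics in $\U$.

\begin{lem}\label{l:U}
There are $\kappa>0$, an integer $k_0\ge0$ and a connected open set $\U\subset\mathcal M$ containing $h_\circ$ with the following properties. The metrics in $\U$ and their inverses are bounded in $C^2$, they satisfy $\Ric\ge\nu-1+\kappa$, and every $i>k_0$ is closable in $\U$. If $\theta\le\theta_0(n)$, one can take $k_0=0$.
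\end{lem}

\begin{proof}
Take the ellipsoid with semi-axes $a=(a_0,\dots,a_\nu)$, scale it to volume $\sigma(S^\nu)$, and pull it back to $S^\nu$ linearly. Apply Moser's construction \cite{Mo}, with the Poisson equation solved on the round sphere so that the reflection is respected. This gives symmetric metrics $h_a\in\mathcal M$ depending smoothly on $a$, with $h_{(1,\dots,1)}=h_\circ$. Since $\theta<1$, we have $\Ric>\nu-1$ for $a$ in a small closed ball $\mathcal Q$ about $(1,\dots,1)$.

Choose $a\in\mathcal Q$ so that the ellipses in the coordinate planes $(x_0,x_2)$ and $(x_1,x_2)$ have incommensurable lengths. We claim that the closed geodesics of $h_a$ have measure zero. Let $\Phi_t$ be the geodesic flow on the unit cotangent bundle. The analytic set $\{(t,\xi):t>0,\ \Phi_t\xi=\xi\}$ is a countable union of connected submanifolds. Differentiating $\Phi_t\xi=\xi$ along one of them and applying the invariant contact form shows that $t$ is constant on it. So there are only countably many periods. For each period $t$, the fixed set of $\Phi_t$ is analytic. It is a proper subset, because the two ellipses are geodesics with no common period. Hence it is null, and the claim follows.

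Let $a'$ be $a$ with $a_0$ and $a_1$ interchanged. The metrics $h_a$ and $h_{a'}$ are isometric, but their equators $\{x_0=0\}$ have different volumes because $a_0\ne a_1$. Apply Theorem \ref{t:ivrii} to the half ellipsoids. The even and odd counting functions of $h_a$ are
\[
c_0\lambda^{\nu/2}\pm c_1\lambda^{(\nu-1)/2}+o(\lambda^{(\nu-1)/2}),
\]
and those of $h_{a'}$ have the same form with $c_1'\neq c_1$. Say $c_1>c_2>c_1'$. For large $i$, define $\lambda$, $j$ and $l$ by
\[
2c_0\lambda^{\nu/2}=i+1,\qquad j=\lfloor c_0\lambda^{\nu/2}+c_2\lambda^{(\nu-1)/2}\rfloor,\qquad l=i+1-j.
\]
Then $\lambda_j^+\le\lambda<\lambda_l^-$ for $h_a$, while $\lambda_l^-\le\lambda<\lambda_j^+$ for $h_{a'}$. So all $i$ above some $k_0$ are closable. Take for $\U$ a small neighbourhood of $\{h_a:a\in\mathcal Q\}$.

For the last assertion, fix $a$, $a'$ and $k_0$ as above; the sign conditions do not depend on the scale $\theta$. Consider an ellipsoid of revolution with one semi-axis $1$ and the others $\delta$. On functions with zero mean on every parallel, the Rayleigh quotient is at least $(\nu-1)/\delta^2$. The first $k_0$ rotation invariant eigenvalues stay bounded as $\delta\to0$, as one sees from test functions supported on disjoint zones. Fix $\delta$ small.

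If the long axis is the $x_1$-axis, odd functions have zero mean on the parallels, so $\lambda_i^+<\lambda_1^-$ for $i\le k_0$. If the long axis is the $x_0$-axis, the first eigenfunction is rotation invariant. By Sturm--Liouville theory it is simple and changes sign once, so it is odd. Hence $\lambda_1^-<\lambda_i^+$ for all $i$.

Now let $\mathcal Q$ be a compact convex set containing the semi-axes of all these ellipsoids and $(1,\dots,1)$. Ellipsoids have positive curvature, so $\Ric>\nu-1$ on $\{h_a:a\in\mathcal Q\}$ once $\theta$ is small. Every $i\ge1$ is closable in a neighbourhood of this family.
\end{proof}

Let $P$ be a two-dimensional subspace of an eigenspace of $L_h$, with orthonormal basis $e,e'$. Put $\psi=e+\sqrt{-1}\,e'$ and
\[
\T(P)=\{(du\odot dv)^\circ:u,v\in P,\ u\perp v\}=\{\operatorname{Re}(c\,d\psi\otimes d\psi)^\circ:c\in\mathbb C\}.
\]
By \eqref{e:var}, the first variation of $L_h$ in the direction $\zeta$, compressed to $P$, is scalar exactly when $\zeta\perp\T(P)$.

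\begin{lem}\label{l:T}
We have $\dim\T(P)=2$. If $P$ and $P'$ belong to different eigenvalues $\lambda$ and $\lambda'$, then $\T(P)\ne\T(P')$.
\end{lem}

\begin{proof}
The eigenvalues of $du\odot dv$ are $\frac12(\langle du,dv\rangle\pm|du||dv|)$ together with $\nu-2$ zeros. So its trace-free part vanishes only where $du=0$ or $dv=0$. For $u,v\ne0$ this set is nowhere dense, by unique continuation. Hence $\dim\T(P)=2$.

Suppose $(du\odot dv)^\circ=(du'\odot dv')^\circ$ for orthogonal pairs in $P$ and $P'$. If $\nu\ge3$, the second largest eigenvalue of both $du\odot dv$ and $du'\odot dv'$ is zero. So these two tensors coincide, and so do their traces. For every $\nu\ge2$,
\[
\operatorname{div}(du\odot dv)^\circ=d\Big(\big(\tfrac12-\tfrac1\nu\big)\langle du,dv\rangle-\tfrac\lambda2uv\Big).
\]
In all cases $\lambda uv-\lambda'u'v'$ is therefore constant. It vanishes because its integral is zero.

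Consequently, $\T(P)=\T(P')$ would imply $\psi'^2=c_1\psi^2+c_2\bar\psi^2$ for constants with $|c_1|\ne|c_2|$. By unique continuation there is a ball on which $\psi=|\psi|e^{\sqrt{-1}\vartheta}\ne0$ and $\nabla\vartheta\ne0$. The vector fields $J=\operatorname{Im}(\bar\psi\nabla\psi)=|\psi|^2\nabla\vartheta$ and $J'=\operatorname{Im}(\bar\psi'\nabla\psi')$ are divergence free. Computing $\operatorname{Im}(\bar\psi'^2\nabla\psi'^2)$ gives
\[
J'=\frac{|c_1|^2-|c_2|^2}{|c_1e^{4\sqrt{-1}\vartheta}+c_2|}\,J .
\]
Taking the divergence shows that the coefficient is constant for $\vartheta$ in an interval. So $c_1c_2=0$. On the ball, $\psi'$ is then a constant multiple of $\psi$ or of $\bar\psi$, which contradicts $\lambda\ne\lambda'$.
\end{proof}

Call $h$ \emph{$K$-simple} if $\lambda_1<\dots<\lambda_{K+1}$. This is an open condition. Part (a) below is the usual codimension two principle; compare \cite{CdV,GK}. A version of the whole lemma for conformal metrics on $S^2$ is in \cite{O2}.

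\begin{lem}\label{l:simple}
\begin{enumerate}[(a)]
\item The $K$-simple metrics are dense in $\U$. If two of them are joined by a path in $\U$, they are joined by a smooth path of $K$-simple metrics in $\U$. The same holds among symmetric metrics, with simplicity required separately in the even and the odd list.
\item If $k_0<i<K$, some $h\in\U$ has $\lambda_i=\lambda_{i+1}$ and no other equality among $\lambda_1,\dots,\lambda_{K+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $\gamma(s)$ be a smooth path. The two-planes in the eigenspaces of the first $K+1$ eigenvalues along $\gamma$ form a compact set. By Lemma \ref{l:T} there are finitely many tensors $\zeta_j$ such that, for the family $\gamma(s)\exp(\sum z_j\zeta_j^\circ)$ with $z$ small, the $z$-derivatives of $L$ compressed to any such plane span the symmetric $2\times2$ matrices modulo scalars.

Suppose that at some $(s,z)$ the equal eigenvalues $\lambda_a=\dots=\lambda_b$, with $a<b$ and $a\le K$, form a full cluster. Nearby, $L$ acts on the corresponding spectral subspace by a smooth symmetric matrix $M$. Where this cluster remains a single eigenvalue we have $M_{11}=M_{22}$ and $M_{12}=0$, and these equations define a submanifold of codimension two.

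Thus the parameters that are not $K$-simple lie in countably many such submanifolds. Their projections to the $z$-space are null. For almost every small $z$ the whole perturbed path is $K$-simple, which proves density. If the original endpoints are $K$-simple, short segments join them to the new ones. In the symmetric case we only use planes $P$ of one parity. Then $\T(P)$ consists of reflection invariant tensors, so the $\zeta_j$ can be taken invariant.

(b) By Lemma \ref{l:U} and part (a), there is a path of symmetric metrics, $K$-simple in each parity, along which $\lambda_j^+-\lambda_l^-$ changes sign, where $j+l=i+1$. At a zero of this difference, $\lambda_i=\lambda_{i+1}$ has multiplicity exactly two.

Choose $K'>K$ with $\lambda_{K'}<\lambda_{K'+1}$ at this metric. Choose a neighbourhood in $\U$ on which this gap and the gaps around $\{\lambda_i,\lambda_{i+1}\}$ stay open. Among its metrics with $\lambda_i=\lambda_{i+1}$, take one with the largest number of distinct values among $\lambda_1,\dots,\lambda_{K'}$. Let $P$ be the double eigenspace.

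Suppose that another of these eigenspaces contains a two-plane $P'$. Lemma \ref{l:T} gives $\zeta\perp\T(P)$ with $\zeta\not\perp\T(P')$. Since $\dim\T(P)=2$, the implicit function theorem gives a curve of metrics with initial velocity $\zeta$ on which $\lambda_i=\lambda_{i+1}$. The other eigenvalue splits to first order along this curve, which contradicts maximality.
\end{proof}

By Baire's theorem we can fix $h_*\in\U$ all of whose eigenvalues are simple.

\begin{defn}
A \emph{$K$-loop} is a smooth path $\gamma:[0,1]\to\U$, equal to $h_*$ near both ends, with the following properties.
\begin{itemize}
\item It is $K$-simple outside a finite set $\mathcal S$. At each $c\in\mathcal S$ there is exactly one equality among $\lambda_1,\dots,\lambda_{K+1}$, and it is not $\lambda_K=\lambda_{K+1}$.
\item The space $E_K(\gamma(s))$ has a smooth orthonormal basis of eigenfunctions $e_i(s)$, with eigenvalues $\mu_i(s)$ and $\mu_i(0)=\lambda_i(h_*)$. For $i\neq j$, the function $\mu_i-\mu_j$ has only simple zeros.
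\end{itemize}
We put $\bar\alpha_i=\int_0^1\alpha(\mu_i(s))\,ds$. We call $k\le K$ a \emph{barrier} if $k=0$ or if $\lambda_k<\lambda_{k+1}$ along $\gamma$. In that case $e_1(s),\dots,e_k(s)$ span $E_k(\gamma(s))$ for all $s$.
\end{defn}

\begin{pro}\label{p:loop}
Given $k_0<k_1<\dots<k_J=K$, there is a $K$-loop for which every $k_j$ is a barrier and
\[
\bar\alpha_i=\int_0^1\frac1{k_j-k_{j-1}}\sum_{k_{j-1}<l\le k_j}\alpha_l(\gamma(s))\,ds\qquad\text{for }k_{j-1}<i\le k_j .
\]
\end{pro}

\begin{proof}
Let $h$ be as in Lemma \ref{l:simple}(b), with double eigenspace $P$, and take $0\ne\zeta\in\T(P)$. Along the analytic family $he^{s\zeta}$, the two analytic eigenvalue branches cross with different slopes. Join the ends of a short piece of this path to $h_*$ by $K$-simple paths, and reparametrize so that the path is stationary at the junctions. The result is a $K$-loop whose branches exchange the positions $i$ and $i+1$.

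A concatenation of such loops permutes each band $(k_{j-1},k_j]$ in a single cycle and keeps every $k_j$ a barrier. Repeat this concatenation $\prod_j(k_j-k_{j-1})$ times, at equal speed. Each branch then starts the concatenation equally often from each position of its band, which gives the formula.
\end{proof}

\section{Harmonic functions on slowly varying cones}\label{s:cone}

Fix a smooth nonincreasing function $b(t)$ that equals $\theta^{-1/\nu}$ for $t\le0$ and $1+t^{-1/2}$ for large $t$. Let $\dot B=b$. On $\R\times S^\nu$ we consider smooth metrics
\begin{equation}\label{e:g}
g=e^{2B(t)}\big(dt^2+h(t)\big),\qquad h(t)\in\U,\qquad h(t)=h_\circ\ \text{ for }t\le t_0,
\end{equation}
where $t_0$ is large. Such a metric is Euclidean near $t=-\infty$, so it extends to a complete metric on $\R^n$. The distance from the origin is $r=\int_{-\infty}^te^B$. Since $de^B/dr=b\to1$, we have $e^B\sim r$ and $\log r\sim t$. Hence the asymptotic volume ratio is $\theta$.

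Let $Z=\frac12h^{-1}\dot h$, which is trace-free. The second fundamental form of the spheres is $e^{-B}(b+Z)$. The Riccati, Codazzi and Gauss equations show that, in an orthonormal frame, $e^{2B}\Ric_g$ has the radial, mixed and tangential parts
\begin{equation}\label{e:ric}
-\nu\dot b-|Z|^2,\qquad\operatorname{div}_hZ,\qquad\Ric_h-\dot b-(\nu-1)b^2-\dot Z-(\nu-1)bZ .
\end{equation}
In particular $\Ric_g\ge0$ for $t\le t_0$.

A \emph{block} is an interval $[t',t'']$ with $t'\ge t_0$ and length $T=(t')^{4/5}$. Suppose that
\begin{equation}\label{e:slow}
\|\dot h\|_{C^2}+\|\ddot h\|_{C^0}\le C/T
\end{equation}
on a block, and that $t'$ is large in terms of $C$. Then the radial part of \eqref{e:ric} is at least $\frac12t^{-3/2}$, the mixed part is $O(t^{-4/5})$, and the tangential part is at least $\kappa/2$. Since $t^{-8/5}=o(t^{-3/2})$, we get $\Ric_g>0$ on the block.

Fix a $K$-loop $\gamma$. For $c\in\mathcal S$ with $\mu_i(c)=\mu_j(c)$, $i\ne j$, put $\zeta_c=-(de_i(c)\odot de_j(c))^\circ$. Choose cut-off functions $\chi_c$ with disjoint supports in $(0,1)$ and $\chi_c=1$ near $c$. To \emph{run $\gamma$} on a block with \emph{control} $\xi\in[-\Xi,\Xi]^{\mathcal S}$, where $\Xi\ge1$, means to set
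\[
h(t)=\gamma(s)\exp\Big(\frac1T\sum_{c\in\mathcal S}\xi_c\chi_c(s)\zeta_c^\circ\Big),\qquad s=\frac{t-t'}T .
\]
We assume that $h=h_*$ on $[t'-\log T,t']$. Before that time, $h$ is arbitrary subject to \eqref{e:g}.

In this section, constants may depend on $\gamma$, $\U$ and $b$, but not on $T$, $\Xi$, $\xi$ or the earlier part of the metric. The length $T$ is large in terms of $\gamma$ and $\Xi$. The terms $o(1)$ tend to zero as $T\to\infty$, uniformly in $\xi$ and in the earlier part of the metric. For large $T$, we have $h(t)\in\U$ and \eqref{e:slow} holds.

A function $u$ is harmonic when
\[
\mathcal Lu:=\ddot u+(\nu-1)b\dot u-L_{h(t)}u=0.
\]
Let $\Lambda(t)$ be the Dirichlet-to-Neumann operator of the ball bounded by $\{t\}\times S^\nu$, so that harmonic functions satisfy $\dot u=\Lambda u$. Green's formula reads
\begin{equation}\label{e:green}
\langle\Lambda(t)u(t),u(t)\rangle=\int_{-\infty}^te^{(\nu-1)(B(\tau)-B(t))}\int\big(\dot u^2+|du|^2_{h(\tau)}\big)\,d\sigma\,d\tau .
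\end{equation}
The operator $\Lambda(t)$ is symmetric and nonnegative, it kills constants, and it depends only on the metric up to time $t$. Thus the spherical mean of a harmonic function is constant in $t$, and $\|u(t)\|$ is nondecreasing.

The $\Lambda(t)$ form a smooth family of first order elliptic pseudodifferential operators with positive principal symbol. So the \emph{adjoint equation} $\dot w=-\Lambda w$ is parabolic. Its forward Cauchy problem is well posed in $C^\infty$, with continuous dependence on $\xi$; see \cite[Ch.~III]{Tr}. For harmonic $u$,
\begin{equation}\label{e:pair}
\langle u(t),w(t)\rangle\ \text{ is independent of }t .
\end{equation}

\begin{lem}\label{l:dtn}
Let $t$ lie in the block.
\begin{enumerate}[(a)]
\item If $e\in E_K(h(t))$ is a unit eigenfunction with eigenvalue $\lambda$, then
\[
\|\Lambda(t)e-\alpha(\lambda,b(t))e\|\le C/T.
\]
\item If $k$ is a barrier and $y\perp E_k(h(t))$ has mean zero, then
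\[
\langle\Lambda(t)y,y\rangle\ge\big(\alpha_{k+1}(h(t))-o(1)\big)\|y\|^2.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) Put $\alpha=\alpha(\lambda,b(t))>0$ and $\tilde u(\tau)=e^{\alpha(\tau-t)}e$. For $\tau\le t$,
\[
|\mathcal L\tilde u|\le F(\tau):=Ce^{\alpha(\tau-t)}\big(\|h(\tau)-h(t)\|_{C^1}+|b(\tau)-b(t)|\big).
\]
The bracket is at most $C(t-\tau)/T$ for $\tau\ge t'-\log T$, and it is bounded for all $\tau$. Define
\[
I(\tau)=\int_{-\infty}^\tau e^{(\nu-1)(B(\tau')-B(\tau))}F(\tau')\,d\tau',\qquad\Psi(\tau)=\int_\tau^tI .
\]
Then $\Psi$ is bounded and $\mathcal L\Psi=-F$. Since $(\nu-1)b\ge1$, we have $I(t)\le C/T$.

Let $u$ be the harmonic extension of $e$. The functions $\pm(u-\tilde u)-\Psi$ are bounded and subharmonic on the punctured ball, and they vanish on its outer boundary. Hence they are nonpositive. Comparing normal derivatives gives $|\Lambda e-\alpha e|\le I(t)$.

(b) Let $u$ be the harmonic extension of $y$, and let $v(\tau)$ be the norm of the projection of $u(t+\tau)$ onto $E_k(h(t))^\perp$. Fix $\ell>0$. On $[t-\ell,t]$ we have $h=h(t)+o(1)$ and $b=1+o(1)$. With $\lambda=\lambda_{k+1}(h(t))$, formula \eqref{e:green} gives
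\[
\langle\Lambda y,y\rangle\ge(1-o(1))\int_{-\ell}^0e^{(\nu-1)\tau}(\dot v^2+\lambda v^2)\,d\tau,\qquad v(0)=\|y\|.
\]
The minimizer of the integral for given $v(0)$ solves $\ddot v+(\nu-1)\dot v=\lambda v$ with $\dot v(-\ell)=0$. The minimum is $\dot v(0)v(0)$. As $\ell\to\infty$ it tends to $\alpha(\lambda)v(0)^2$, locally uniformly in $\lambda>0$.
\end{proof}

Let $k$ be a barrier, and let $\Pi_k$ be the orthogonal projection onto $E_k(h(t))$. Then $\|\dot\Pi_k\|\le C/T$. For a mean-zero solution of $\dot v=\pm\Lambda v$, write $x_k=\Pi_kv$ and $y_k=v-x_k$. Lemma \ref{l:dtn} and the symmetry of $\Lambda$ give
\begin{equation}\label{e:xy}
\begin{split}
\dot x_k&=\pm\alpha(L_{h(t)},b(t))x_k+O(\|v\|/T),\\
\pm\tfrac12\tfrac d{dt}\|y_k\|^2&\ge\big(\alpha_{k+1}(h(t))-o(1)\big)\|y_k\|^2-\tfrac CT\|x_k\|\|y_k\| .
\end{split}
\end{equation}
The difference $\alpha_{k+1}-\alpha_k$ is bounded below along the loop. Comparing the logarithmic derivatives of $\|x_k\|$ and $\|y_k\|$ at $\|y_k\|=\eta\|x_k\|$, we obtain the following for each fixed $\eta>0$ and large $T$.
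\begin{itemize}
\item[(I)] For harmonic functions, each of the conditions $\|y_k\|\ge\eta\|x_k\|$ and $\|y_k\|>\eta\|x_k\|$ persists as $t$ increases. While it holds and $y_k\neq0$, we have $\frac d{dt}\log\|y_k\|\ge\alpha_{k+1}(h(t))-o(1)$.
\item[(II)] For adjoint solutions, the condition $\|y_k\|\le\eta\|x_k\|$ persists as $t$ increases.
\end{itemize}

The next proposition is the main step. It is an asymptotic integration of Levinson type, in which each crossing creates one obstruction and supplies one control. The matching argument is a continuous analogue of the one in \cite{O2}.

\begin{pro}\label{p:block}
There is $\Xi=\Xi(\gamma)$ with the following property. For large $T$ one can choose the control so that the adjoint equation has solutions $w_1,\dots,w_K$ on the block with
\[
w_i(t')=e_i(0)+o(1),\qquad w_i(t'')=e^{-T(\bar\alpha_i+o(1))}\big(e_i(1)+o(1)\big).
\]
\end{pro}

\begin{proof}
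\emph{Step 1: reduction to an ordinary differential equation.} Project the $e_i(s)$ onto $E_K(h(t))$ and orthonormalize. This gives a frame depending smoothly on $s$ and $\xi/T$.

Consider adjoint solutions with $w(t')\in E_K(h_*)$. By (II) they satisfy $\|y_K\|\le o(1)\|x_K\|$. By \eqref{e:xy}, $x_K$ then never vanishes unless $w=0$. So $w(t)$ is a linear function of the coordinate vector $x(t)\in\R^K$ of $x_K$, and
\[
\dot x=-(\mathsf A+\mathsf R)x,\qquad\|\mathsf R\|\le C/T .
\]
Here $\mathsf A$ is the symmetric matrix of $\alpha(L_{h(t)},b(t))$ in the frame, and $\mathsf R$ is continuous in $(t,\xi)$.

Put $f_i(t)=\alpha(\mu_i(s),b(t))$ and $\mathsf G=\mathsf A+\mathsf R-\operatorname{diag}(f_i)$. Then $\|\mathsf G\|\le C\Xi/T$. Suppose $\mu_i(c)=\mu_j(c)$ with $i\ne j$. At $s=c$ and $\xi=0$, the derivative of $\mathsf A_{ij}$ with respect to $\xi_c/T$ is
\[
\partial_\lambda\alpha(\mu_i(c),b)\int|\zeta_c|^2d\sigma>0
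\]
by \eqref{e:var}. The variation of the frame does not contribute, because the two eigenvalues agree. Hence there are $\delta,\kappa_0>0$ such that, for $|s-c|\le\delta$,
\begin{equation}\label{e:sign}
\mathsf G_{ij},\ \mathsf G_{ji}=\kappa_c(t)\frac{\xi_c}T+O(T^{-1})+O(\Xi^2T^{-2}),\qquad\kappa_0\le\kappa_c(t)\le C.
\end{equation}

For each $i$ we seek a solution whose coordinates are $x_i=\rho_i$ and $x_j=\rho_iz_{ji}$ for $j\ne i$. The equations become
\begin{equation}\label{e:z}
\dot z_{ji}+(f_j-f_i)z_{ji}=F_{ji}:=-\mathsf G_{ji}+Q_{ji}(z),\qquad\dot\rho_i/\rho_i=-f_i+O(\Xi/T)
\end{equation}
as long as $|z|\le1$. On that set, $Q(0)=0$ and $Q$ has Lipschitz constant at most $C\Xi/T$.

\emph{Step 2: piecewise solutions.} Fix an ordered pair $(j,i)$, and cut the block at the zeros of $\beta=f_j-f_i$. These zeros do not depend on $\xi$. On a piece where $\beta>0$, impose $z_{ji}=0$ at the left end. On a piece where $\beta<0$, impose $z_{ji}=0$ at the right end.

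The zeros of $\mu_j-\mu_i$ are simple, so $|\beta(t)|$ is at least $(CT)^{-1}$ times the distance from $t$ to the ends of the piece. Hence, within a piece,
\begin{equation}\label{e:gauss}
\Big|\int_\tau^t\beta\Big|\ge\frac{(t-\tau)^2}{CT}.
\end{equation}
The solution operator $F_{ji}\mapsto z_{ji}$ therefore has norm at most $C\sqrt T$ in the supremum norm. By the contraction principle, \eqref{e:z} has a unique small piecewise solution with these end conditions. It depends continuously on $\xi$ and satisfies
\[
|z|\le C\Xi T^{-1/2},\qquad|Q(z)|\le C\Xi^2T^{-3/2}.
\]

\emph{Step 3: matching.} Where $\beta$ passes from negative to positive, both one-sided values of $z_{ji}$ are zero. A jump can occur only where $\beta$ passes from positive to negative. Each $c\in\mathcal S$ is such a point for exactly one ordered pair $(j,i)$.

Let $t_c=t'+cT$, let $I_c$ be the union of the two pieces adjacent to $t_c$, and let $\omega(t)=\exp\int_{t_c}^t\beta$. Then
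\[
z_{ji}(t_c+)-z_{ji}(t_c-)=-\int_{I_c}\omega F_{ji}\,dt .
\]
Since $|\beta|\le C|t-t_c|/T$, we have $\int_{I_c}\omega\ge\sqrt T/C$. By \eqref{e:gauss}, $\omega$ is exponentially small in $T$ where $|s-c|>\delta$. So \eqref{e:sign} shows that the jump, multiplied by $T/\int_{I_c}\omega$, equals
\[
\bar\kappa\,\xi_c+O(1)+O(\Xi^2T^{-1/2}),\qquad\bar\kappa\ge\kappa_0/2 .
\]
The $O(1)$ term is bounded independently of $\Xi$. Choose first $\Xi$ and then $T$ large. The jump at $c$ is then positive on the face $\xi_c=\Xi$ and negative on the face $\xi_c=-\Xi$. By the Poincar\'e--Miranda theorem, all jumps vanish for some $\xi$.

For this control, $z=o(1)$ solves \eqref{e:z} on the whole block. Taking $\rho_i(t')=1$, we get $\log\rho_i(t'')=-T(\bar\alpha_i+o(1))$. The corresponding adjoint solutions are the required $w_i$.
\end{proof}

\begin{coro}\label{c:block}
Use the control of Proposition \ref{p:block}. Let $k$ be a barrier, and let $u$ be a mean-zero harmonic function on $\{t\le t''\}$, smooth up to the boundary.
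\begin{enumerate}[(a)]
\item If $k\ge1$ and $\|y_k\|\le\|x_k\|$ at $t''$, then the same holds at $t'$, and
\[
\|u(t'')\|\le\exp\big(T(\max_{i\le k}\bar\alpha_i+o(1))\big)\|u(t')\| .
\]
\item If $k<K$ and $\|y_k\|\ge\|x_k\|$ at $t'$, then the same holds at $t''$, and
\[
\|u(t'')\|\ge\exp\big(T(\min_{k<i\le K}\bar\alpha_i-o(1))\big)\|u(t')\| .
\]
\end{enumerate}
\end{coro}

\begin{proof}
The persistence statements follow from (I). By \eqref{e:pair},
\begin{equation}\label{e:transfer}
\langle u(t''),e_i(1)+o(1)\rangle=e^{T(\bar\alpha_i+o(1))}\langle u(t'),e_i(0)+o(1)\rangle,\qquad i\le K.
\end{equation}
In case (a), the $e_i(1)$ with $i\le k$ form an orthonormal basis of $E_k(h_*)$, and they carry at least half of $\|u(t'')\|^2$. So \eqref{e:transfer} gives the bound.

In case (b), suppose first that $\|y_K\|\ge\frac12\|x_K\|$ at $t'$. The bound then follows from (I), because $\lambda_{K+1}\ge\mu_i$ along the loop. Otherwise $\|y_K\|^2\le\frac15\|u\|^2$ and $\|x_k\|^2\le\frac12\|u\|^2$ at $t'$. The $e_i(0)$ with $k<i\le K$ then carry at least $\frac3{10}$ of $\|u(t')\|^2$, and \eqref{e:transfer} again gives the bound.
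\end{proof}

\section{Polynomial growth harmonic functions}

Let $\gamma_1,\gamma_2,\dots$ be any sequence of loops as above, where $K$ may vary. We associate with it a metric in $\mathcal G(n,\theta)$.

Put $t_{l+1}=t_l+t_l^{4/5}$, with $t_0$ large. On $[t_0,t_1]$, follow a fixed smooth path in $\U$ from $h_\circ$ to $h_*$ that is constant near its ends. Choose $\tau_1=t_1<\tau_2<\cdots$ tending to infinity, and run $\gamma_J$ on every block with $\tau_J\le t_l<\tau_{J+1}$. Take $t_0$ and the $\tau_J$ so large that, on each block where $\gamma_J$ is run:
\begin{itemize}
\item $\Ric_g>0$ and Proposition \ref{p:block} applies;
\item the errors $o(1)$ in Corollary \ref{c:block} are at most $1/J$;
\item $h=h_*$ on a final interval of length $2\log T$.
\end{itemize}
For large $t_0$, the curvature condition and the last condition also hold on the initial block. The last condition supplies the hypothesis of Section \ref{s:cone} for the next block. Since $\Lambda(t)$ depends only on the metric up to time $t$, the controls can be chosen block after block. The result is a metric $g\in\mathcal G(n,\theta)$ for which Corollary \ref{c:block} holds on every block after the first.

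Note that $\U\subset\mathcal Y_\theta$, so Lemma \ref{l:weyl} holds uniformly on $\U$.

\begin{proof}[Proof of Theorem \ref{t:sharp}]
The upper bounds follow from Theorem \ref{t:upper}. Fix an infinite sequence $k_0<k_1<k_2<\cdots$, and let $\gamma_J$ be the loop of Proposition \ref{p:loop} for $k_0,\dots,k_J$. Put
\[
q_j=\sup_{h\in\U}\frac1{k_j-k_{j-1}}\sum_{k_{j-1}<l\le k_j}\alpha_l(h).
\]
For $J\ge j$, the index $k_j$ is a barrier of $\gamma_J$. Since $\alpha_l$ is nondecreasing in $l$, we also have $\bar\alpha_i\le q_j$ for all $i\le k_j$. We claim that
\begin{equation}\label{e:claim}
\dim H^q(\R^n,g)\ge k_j\qquad\text{for all }j\ge1\text{ and }q>q_j .
\end{equation}

Fix $a$ with $t_a\ge\tau_j$. For $l>a$, let $U_l$ be the $k_j$-dimensional space of harmonic functions on $\{t\le t_l\}$ with boundary values in $E_{k_j}(h_*)$. Apply Corollary \ref{c:block}(a) to the blocks between $t_a$ and $t_l$, working inwards. For $u\in U_l$ and $\epsilon>0$ we get
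\[
\|u(t_i)\|\le C_\epsilon e^{(q_j+\epsilon)t_i}\|\Pi_{k_j}u(t_a)\|,\qquad a\le i\le l,
\]
with $C_\epsilon$ independent of $l$. In particular, $u\mapsto\Pi_{k_j}u(t_a)$ is a bijection from $U_l$ onto $E_{k_j}(h_*)$.

Take the preimages of a fixed basis and let $l\to\infty$. By interior estimates, a subsequence converges to $k_j$ linearly independent entire harmonic functions that satisfy the same bounds. Now $\|u(t)\|$ is nondecreasing, $t_{i+1}/t_i\to1$ and $\log r\sim t$. So the mean of $u^2$ over $B_r$ is $O(r^{2q_j+4\epsilon})$. Theorem \ref{t:facts}(a) turns this into a pointwise bound, which proves \eqref{e:claim}.

By Lemma \ref{l:weyl}, as $k_j\to\infty$ with $k_{j-1}/k_j\to0$,
\begin{equation}\label{e:qj}
q_j=(1+o(1))\frac\nu{\nu+1}\Big(\frac{k_j}{W_n\theta}\Big)^{1/\nu},\qquad\text{that is,}\qquad k_j=(1+o(1))A_nW_n\theta\,q_j^\nu .
\end{equation}
To prove (a), choose a sequence with $k_{j-1}/k_j\to0$ and apply \eqref{e:claim} with $q=q_j+1$. To prove (b), fix $\eta\in(0,1)$ and, for each large $q$, choose a sequence with $k_1=\lfloor(1-\eta)A_nW_n\theta q^\nu\rfloor$. Then $q_1<q$ by \eqref{e:qj}, so \eqref{e:claim} gives $\dim H^q\ge k_1$.
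\end{proof}

\begin{proof}[Proof of Theorem \ref{t:none}]
Let $\gamma_J$ be the loop of Proposition \ref{p:loop} with the single band $(k_0,k_0+J]$. Then $k_0$ is a barrier of every $\gamma_J$. By Lemma \ref{l:weyl}, the common value of the $\bar\alpha_i$ on this band tends to infinity with $J$.

Let $u\ne0$ be an entire harmonic function with spherical mean zero and $\Pi_{k_0}u(t_1)=0$. By the maximum principle and unique continuation, $u(t_1)\ne0$. Corollary \ref{c:block}(b) with $k=k_0$ applies successively on all blocks after $t_1$. It gives $t_l^{-1}\log\|u(t_l)\|\to\infty$, so $u$ does not have polynomial growth.

Hence $u\mapsto\Pi_{k_0}u(t_1)$ is injective on the mean-zero harmonic functions of polynomial growth. Therefore $\dim\bigcup_qH^q(\R^n,g)\le k_0+1$. If $\theta\le\theta_0(n)$, Lemma \ref{l:U} allows $k_0=0$, and only the constants remain.
\end{proof}

\end{document}
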